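\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\tM}{\widetilde{\mathcal M}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\wt}{\widetilde}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\supp}{supp}

\title{Lorentzian Calder\'on problem on non-trapping manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a non-trapping stationary spacetime is determined, among all
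smooth globally hyperbolic spacetimes, by measurements of linear waves in a
timelike tube. The same holds for non-trapping metrics that are real analytic
in time, and for a residual set of smooth non-trapping metrics. A potential is
recovered together with the metric, up to the conformal gauge. There are no
assumptions on curvature, convexity or conjugate points, and the coefficients
are not assumed to be known at early or late times. The proof uses unique
continuation for only one of the two operators being compared. This gives a
one-sided constraint on the light rays of the other, and a rigidity property of
Legendrian spheres turns the constraint into a conformal map.
\end{abstract}

\maketitle

\section{Introduction}

Let $(\M,g)$ be a globally hyperbolic spacetime of dimension $1+n$, $n\ge2$.
Spacetimes are smooth, connected, time-oriented and without boundary, and have
the signature $(-,+,\dots,+)$. Let $V\in C^\infty(\M;\R)$ and write
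\[
P=\Box_g+V,\qquad \Box_g=-\operatorname{div}_g\nabla_g .
\]
We denote the retarded and advanced inverses of $P$ by $G^+$ and $G^-$. The
source-to-solution map of an open set $U\subset\M$ is
\[
L_Uf=(G^+f)|_U,\qquad f\in C_c^\infty(U).
\]
The Lorentzian Calder\'on problem asks whether $L_U$ determines $(\M,g,V)$.
Boundary measurements correspond to the case where $U$ is the exterior of a
timelike cylinder, see Corollary~\ref{cor_bdry}.

Let $(\tM,\wt g,\wt V)$ be a second globally hyperbolic spacetime with a smooth
real potential. We say that it has the \emph{same data on $U$} if there is a
time orientation preserving isometry $\phi_0$ from $U$ onto an open set
$\wt U\subset\tM$ such that $L_U\phi_0^*=\phi_0^*\wt L_{\wt U}$. This is the
case if $\phi_0$ extends to a diffeomorphism $\phi:\M\to\tM$ satisfying
\begin{equation}\label{gauge}
\phi^*\wt g=\kappa^{\frac4{n-1}}g,\qquad
\phi^*\wt V=\kappa^{-\frac{n+3}{n-1}}P\kappa
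\end{equation}
for a smooth positive function $\kappa$. Our aim is to prove the converse with
no further assumption on $(\tM,\wt g,\wt V)$.

The hypotheses therefore concern the first spacetime only. We take
$\M=\R\times N$ and $U=\R\times\omega$, where $N$ is a closed connected
manifold and $\omega\subset N$ is open and non-empty. We write $t$ for the
coordinate on $\R$, orient time by $t$, and fix an auxiliary Riemannian metric
on $N$. The first hypothesis keeps the speed of light and the rate of clocks
bounded from below.
\begin{enumerate}
\item[(H1)] The covector $dt$ is timelike, and there is $c>0$ such that
$g(\p_t+X,\p_t+X)\le-c$ at all times and for all $X\in TN$ with $|X|\le c$.
\end{enumerate}
As $N$ is compact, (H1) implies global hyperbolicity. The second hypothesis
says that the unknown region $\M\setminus U$ is non-trapping.
\begin{enumerate}
\item[(H2)] Every inextendible null geodesic meets $U$.
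\end{enumerate}
The third is local unique continuation.
\begin{enumerate}
\item[(H3)] If $u\in H^1_\loc$ solves $Pu=0$ near a point $p$, and vanishes on
one side of a smooth timelike hypersurface through $p$, then $u=0$ near $p$.
\end{enumerate}

\begin{theorem}\label{t0}
Suppose that $(\M,g,V)$ satisfies (H1)--(H3). Let $(\tM,\wt g)$ be any smooth
globally hyperbolic spacetime and let $\wt V\in C^\infty(\tM;\R)$. If the two
have the same data on $U$, then $\phi_0$ extends to a diffeomorphism
$\phi:\M\to\tM$ satisfying \eqref{gauge}. If $V=0$ and $\wt V=0$, then $\phi$
is an isometry.
\end{theorem}

\subsection{On the unique continuation hypothesis}

Hypothesis (H3) holds for explicit classes of operators, and it also holds
generically. We give the space of smooth pairs $(g,V)$ the Whitney $C^\infty$
topology. The pairs satisfying (H1)--(H2) form an open subset of it.

\begin{corollary}\label{cor0}
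The conclusion of Theorem~\ref{t0} holds for
\begin{enumerate}
\item[(a)] every pair $(g,V)$ that satisfies (H1)--(H2) and is independent of
$t$, or more generally real analytic in $t$, locally uniformly;
\item[(b)] every pair in a residual subset of the set of smooth pairs
satisfying (H1)--(H2).
\end{enumerate}
\end{corollary}

In both cases the competing spacetime is arbitrary. In particular, no
time-dependent medium can imitate a non-trapping stationary one. We state this
also for boundary data. Let $M_0$ be a compact connected manifold with smooth
boundary. For a metric on $\R\times M_0$ with $dt$ and the boundary timelike,
the Dirichlet-to-Neumann map is
$\Lambda_{g,V}:u|_{\R\times\p M_0}\mapsto\p_\nu u|_{\R\times\p M_0}$, where $u$
runs over the smooth solutions of $Pu=0$ that vanish for $t\ll0$.

\begin{corollary}\label{cor_bdry}
Let $g$ and $V$ be independent of $t$ on $\R\times M_0$, with $dt$ and $\p_t$
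timelike. Suppose that every null geodesic, continued through its tangencies
with the boundary, leaves $\R\times M_0$ in finite time. Let $\wt g$ be any
smooth Lorentzian metric on $\R\times M_0$ with $dt$ timelike, let $\wt V$ be
smooth and real, and suppose that $(\wt g,\wt V)$ and $(g,V)$ agree to infinite
order on the boundary. If $\Lambda_{g,V}=\Lambda_{\wt g,\wt V}$, then
\eqref{gauge} holds for a diffeomorphism $\phi$ of $\R\times M_0$ that fixes
the boundary. If $V=\wt V=0$, then $\phi^*\wt g=g$.
\end{corollary}

We do not prove uniqueness for \emph{all} smooth non-trapping operators.
Hypothesis (H3) fails for some smooth coefficients \cite{Al,AB}, and we have
not been able to remove it. Some form of unique continuation is necessary for
the last claim in Theorem~\ref{t0}. Indeed, if $\Box_gw=0$, $w>-1$ and
$w|_U=0$, then $g$ and $(1+w)^{4/(n-1)}g$ have the same data on $U$.

\subsection{Previous literature}

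When both operators are independent of time and the metrics are products, the
problem is solved by the Boundary Control method of Belishev \cite{Bel} and
Belishev and Kurylev \cite{BK}, together with Tataru's unique continuation
theorem \cite{Ta}. Eskin \cite{E1,E2} extended the method to coefficients that
are real analytic in time, under a geometric control condition. Separable time
dependence is treated in \cite{CJLT}. In all these results \emph{both}
operators belong to the restricted class, since unique continuation is applied
to each of them. They do not exclude that a smooth time-dependent operator has
the same data as a static one. Corollary~\ref{cor0}(a) excludes this in the
non-trapping case.

Alexakis, Feizmohammadi and Oksanen \cite{AFO1,AFO2} were the first to treat
open sets of smooth metrics. They recover $V$ on a known manifold that is
non-trapping, has no null cut points and satisfies a curvature bound. Filippas
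and Oksanen \cite{FO} recover compactly supported potentials on a known
manifold that is smoothly foliated by null cones. Earlier results reduce the
problem to the light ray transform \cite{SY}, which was inverted in certain
real analytic and stationary geometries \cite{St,FIO}.

For unknown smooth metrics, the closest results are due to Oksanen, Rakesh and
Salo \cite{ORS1,ORS2}. They compare two globally hyperbolic metrics on
$\R^{1+n}$ that are Minkowskian outside a compact set of spacetime. One of them
is assumed to be close to the Minkowski metric, or more generally to carry
suitable families of plane waves without caustics. As in \cite{ORS2}, our
hypotheses concern only one of the two metrics. Here, however, that metric may
have arbitrary caustics, the topology of the other manifold is unknown, and the
two are not assumed to agree at any time. On the other hand, \cite{FO,ORS1,ORS2}
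use less data than we do, and the results in \cite{AFO1,AFO2,FO,ORS2} cover
operators for which (H3) may fail. Thus Theorem~\ref{t0} does not contain them.

Counterexamples on certain non-compact domains are given in \cite{OS}. For
non-linear equations, the conformal class can be recovered from the interaction
of waves \cite{KLU}. A solution to the Riemannian Calder\'on problem for smooth
metrics has been announced in \cite{OAI}. In that problem unique continuation
is available for both operators.

\subsection{Outline of the key ideas}

We extend $\phi_0$ step by step across timelike hypersurfaces. Let $p_0$ lie on
the boundary of the region $W$ where the two spacetimes have been identified.
Consider a small causal diamond $D$ that contains $p_0$ and has its axis in
$W$.

As in \cite{AFO1}, we combine unique continuation with observability, but we
apply the two to different operators. By unique continuation for $P$, a wave
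$u$ generated in $D$ is a limit of waves generated near the axis. The sources
may diverge in this limit. Nevertheless, the waves that the same sources
generate in $\tM$ converge, because they converge on $\wt U$ and satisfy an
observability estimate of the type in \cite{BLR}. For waves with small support
this estimate needs no unique continuation. We obtain a transfer operator $\T$
that maps waves generated in $D$ to waves generated in the corresponding
diamond $\wt D$.

This gives only an inclusion: a light ray that meets $D$ corresponds to a light
ray that meets the closure of $\wt D$. The main new observation is that the
inclusion is rigid. The rays through a point on the edge of $D$ correspond to a
Legendrian sphere whose front lies in a half-space and touches its boundary
with both coorientations. Such a sphere, if it is close to a fiber, is a fiber
(Lemma~\ref{lem_leg}). Hence points correspond to points, and $\phi$ extends as
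a conformal map.

It then follows that $\T$ is close to the identity on small diamonds, and so
the inclusion between the two spaces of waves is an equality. This gives unique
continuation in small diamonds for the second operator as well. Consequently
$\T$ is local, and the potentials agree. This last step is a version of the
principle, familiar from Gelfand--Levitan theory, that an isometry which is
triangular together with its inverse is diagonal.

\section{Strengthened main result}\label{sec_strong}

\subsection{Local extension result}

In this section $\M$ is any globally hyperbolic spacetime. Objects on $\tM$
carry a tilde. We write $E=G^+-G^-$, and all pairings are bilinear and use the
Lorentzian volume.

\begin{definition}
A \emph{gauge map} on an open set $W\subset\M$ is a time orientation preserving
local diffeomorphism $\phi:W\to\tM$ that satisfies \eqref{gauge} for a smooth
$\kappa>0$. We write $\phi^\sharp v=\kappa\,\phi^*v$, and let
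$\phi_\sharp:C_c^\infty(W)\to C_c^\infty(\tM)$ be the transpose of
$\phi^\sharp$. Gauge maps $\phi_1$ on $W_1$ and $\phi_2$ on $W_2$ are
\emph{compatible} if
\[
Ef=\phi_1^\sharp\wt E\phi_{2\sharp}f\quad\text{on $W_1$, for all }
f\in C_c^\infty(W_2).
\]
\end{definition}

Compatibility is a symmetric relation, since the transpose of $E$ is $-E$. The
conditions \eqref{gauge} mean that
$P\phi^\sharp v=\kappa^{\frac{n+3}{n-1}}\phi^*\wt Pv$ for all $v$. If the two
spacetimes have the same data on $U$, then $\phi_0$ is a gauge map with
$\kappa=1$, because $L_UPu=u$ for $u\in C_c^\infty(U)$. Moreover,
\begin{equation}\label{green}
G^\pm f=\phi_0^\sharp\wt G^\pm\phi_{0\sharp}f\quad\text{on $U$, for all }
f\in C_c^\infty(U),
\end{equation}
so that $\phi_0$ is compatible with itself.

\begin{theorem}\label{thm_local}
Let $\phi_0$ be an injective gauge map on an open set $U\subset\M$, compatible
with itself. Let $\rho$ be smooth in a neighborhood $\cO$ of $p_0\in\M$, with
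$\rho(p_0)=0$ and $d\rho(p_0)\ne0$ spacelike. Let $\phi$ be a gauge map on
$W=\{p\in\cO:\rho(p)>0\}$, compatible with itself and with $\phi_0$. Suppose
that (H3) holds in $\cO$ and that every inextendible null geodesic through
$p_0$ meets $U$. Then there is a gauge map on a neighborhood $\cO_1$ of $p_0$
that coincides with $\phi$ on $W\cap\cO_1$.
\end{theorem}

\subsection{Formulation in the presence of trapping}

Theorem~\ref{thm_local} gives the following stronger version of
Theorem~\ref{t0}. It allows trapping and horizons elsewhere in $\M$.

\begin{theorem}\label{thm_main}
Let $\M$ be globally hyperbolic and contain an open subset $\R\times N$, where
$N$ is a connected manifold, not necessarily compact. Let $\omega\subset N$ be
open and non-empty, and set $U=\R\times\omega$. Suppose that
\begin{enumerate}
\item[(i)] for each compact $K\subset N$ there is $c>0$ such that $\p_t+X$ is
future timelike on $\R\times K$ whenever $|X|\le c$;
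\item[(ii)] every inextendible null geodesic that meets $\R\times N$ meets $U$;
\item[(iii)] (H3) holds in $\R\times N$.
\end{enumerate}
If $(\tM,\wt g,\wt V)$ has the same data on $U$, then $\phi_0$ extends to an
injective gauge map on $\R\times N$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t0}]
Theorem~\ref{thm_main} gives an open embedding $\phi:\M\to\tM$. Suppose that
its image has a boundary point $q=\lim\phi(t_j,x_j)$. Since $N$ is compact,
$|t_j|\to\infty$, and by symmetry we may assume that $t_j\to+\infty$. Let
$x_0\in\omega$. By (H1) there is $C$ such that $(t,x_0)\le(t_j,x_j)$ for
$t\le t_j-C$. Hence the curve $\phi_0(t,x_0)$, $t\ge0$, lies in the compact set
$J^+(\phi_0(0,x_0))\cap J^-(q)$, and so it has finite proper time. This
contradicts (H1), because $\phi_0$ is an isometry. Thus $\phi$ is onto. If both
potentials vanish, then $\kappa-1$ solves $\Box_g(\kappa-1)=0$ and vanishes on
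$U$. It vanishes everywhere by Lemma~\ref{lem_cyl} below.
\end{proof}

\subsection{Organization of the paper}

Section~\ref{sec_uc} fixes the notation and draws the consequences of (H3) that
we need. Corollaries~\ref{cor0} and \ref{cor_bdry} are proved in
Section~\ref{sec_ex}. We identify the light rays of the two spacetimes in
Section~\ref{sec_rays}, and construct the transfer operator in
Section~\ref{sec_transfer}. Theorems~\ref{thm_local} and \ref{thm_main} are
proved in Sections~\ref{sec_local} and \ref{sec_global}.

\section{Radar times and unique continuation in small diamonds}\label{sec_uc}

\subsection{Notations}

We write $p\le q$ and $p\ll q$ for the causal and chronological relations, and
$J^\pm$, $I^\pm$ for the corresponding futures and pasts. We use the following
standard facts about a globally hyperbolic spacetime.

The relation $\le$ is closed. Each point has arbitrarily small causally convex
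neighborhoods contained in a convex normal neighborhood. We call these
\emph{small neighborhoods}. Two points of a small neighborhood are joined by at
most one causal geodesic, and are causally or chronologically related exactly
when they are joined by a causal or timelike geodesic \cite[Chapter 14]{ON}. A
sufficiently small spacelike disc lies in a level set of a temporal function
whose level sets are Cauchy surfaces \cite{BS}. Our Cauchy surfaces are smooth
and spacelike.

A \emph{finite energy solution} is a solution of $Pu=0$ on $\M$ with compactly
supported Cauchy data in $H^1\times L^2$. These are exactly the functions $EF$
with $F\in L^2_c(\M)$, and $F$ can be chosen with support in any neighborhood
of the support of the Cauchy data. Indeed, one can take $F=[P,\chi]u$, where
$\chi$ increases from $0$ to $1$ near the Cauchy surface. If $v\in H^1_\loc$ is
a solution and $\Sigma$ is a Cauchy surface with unit normal $\nu$, then
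Green's formula gives
\begin{equation}\label{wronskian}
\langle F,v\rangle=\pm\int_\Sigma(v\,\p_\nu EF-EF\,\p_\nu v).
\end{equation}
See \cite[Chapter 3]{BGP}.

The twisted wave front set of the kernel of $E$ is equal to the set of pairs of
non-zero null covectors that lie on a common bicharacteristic
\cite[Theorem 6.5.3]{DH}. Microlocal Sobolev regularity of solutions is
constant along bicharacteristics \cite[Theorem 26.1.4]{Ho4}. The solution
operator of the Cauchy problem is a sum of two Fourier integral operators,
associated with the bicharacteristic flows on the two halves of the null cone
\cite[Section 5.1]{Du}.

\subsection{Deformations of timelike curves}

The next lemma is the usual passage from local unique continuation to the
timelike tube property, cf.\ \cite{Str,SW}.

\begin{lemma}\label{lem_tube}
Let $O_0\subset O\subset\R\times\R^n$ be open sets in a coordinate chart, and
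suppose that (H3) holds in $O$. Let $\mu_s:[a,b]\to\R^n$, $0\le s\le1$, be
continuous in $(s,t)$ and piecewise smooth in $t$. Suppose that the tangent
vectors $(1,\dot\mu_s(t))$ of the graphs lie in a compact set of future
timelike vectors over $O$, and that the graph of $\mu_0$ and the end points of
all the graphs lie in $O_0$. Then there is a neighborhood $O_1$ of the graph of
$\mu_1$ such that every solution $u\in H^1_\loc(O)$ that vanishes on $O_0$
vanishes on $O_1$. The same $O_1$ works for all operators that satisfy (H3) in
$O$ and whose metrics are sufficiently close to $g$ in $C^0$.
\end{lemma}

\begin{proof}
Choose $r>0$ with the following properties. The closed $3r$-neighborhoods of
the graphs lie in $O$. Those of the graph of $\mu_0$ and of the end points lie
in $O_0$. The tangent vectors remain future timelike when their base points are
moved by at most $3r$. These properties persist under $C^0$-small changes of
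$g$.

Mollify $\mu_s$ in $t$ on a scale much smaller than $r$, shortening $[a,b]$
accordingly, and call the result $\nu_s$. Let
$Z_s=\{(t,x):|x-\nu_s(t)|<r\}$. Since timelike cones are convex,
$(1,\dot\nu_s(t))$ is timelike at each point $(t,x)\in\overline{Z_s}$. Thus the
lateral boundary of $Z_s$ is a smooth timelike hypersurface. The end discs of
$Z_s$ and the set $\overline{Z_0}$ lie in $O_0$. Suppose that there is a first
$s$ for which $\overline{Z_s}$ meets $\supp u$. Then $s>0$, $u=0$ in the
interior of $Z_s$, and $\supp u$ meets the lateral boundary away from the ends.
This contradicts (H3). We may take $O_1=O_0\cup\operatorname{int}Z_1$.
\end{proof}

\begin{lemma}\label{lem_cyl}
Suppose that (i) and (iii) in Theorem~\ref{thm_main} hold. A solution in
$H^1_\loc(\R\times N)$ that vanishes on $\R\times\omega$ vanishes identically.
\end{lemma}

\begin{proof}
Let $B\Subset N$ be a coordinate ball, $x_0\in B\cap\omega$ and
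$(t_1,x_1)\in\R\times B$. Apply Lemma~\ref{lem_tube} to
\begin{equation}\label{curves}
\mu_s(t)=x_0+s\chi(t)(x_1-x_0),
\end{equation}
where $\chi\in C_c^\infty(\R;[0,1])$ has a small derivative and equals $1$
exactly at $t=t_1$. This shows that the solution vanishes on $\R\times B$. The
claim follows since $N$ is connected.
\end{proof}

\subsection{Radar times}\label{sec_radar}

Let $\ell$ be a future timelike curve in a small neighborhood, and let
$p\notin\ell$ be in the same neighborhood. The \emph{radar times} $t^+(p)$ and
$t^-(p)$ are the parameters at which $\ell$ meets the future and the past light
cone of $p$. The cones are transversal to $\ell$, so $t^\pm$ are smooth on the
open set where they are defined. There holds
\begin{equation}\label{radar}
p\le\ell(b)\iff t^+(p)\le b,\qquad \ell(a)\le p\iff a\le t^-(p),
\end{equation}
and likewise for $\ll$ and $<$. The covectors $dt^\pm(p)$ are null and positive
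on future timelike vectors, and they generate the null geodesics from $p$ to
$\ell(t^\pm(p))$. They are linearly independent, since the timelike related
points $\ell(t^-(p))$ and $\ell(t^+(p))$ do not lie on a common null geodesic.

Let now $p_0$, $\rho$ and $W$ be as in Theorem~\ref{thm_local}. We choose
coordinates $(t,x)$ centered at $p_0$ such that $g(p_0)$ is the Minkowski
metric, $W=\{x_n>0\}$ near $p_0$, and $t$ is a global temporal function whose
level sets $\Sigma_\tau=\{t=\tau\}$ are Cauchy surfaces. These coordinates are
used throughout Sections~\ref{sec_rays}--\ref{sec_local}.

For small $\eps>0$ and a unit vector $\theta\in\R^n$ with $\theta_n\ge1/2$, the
curve
\[
\ell(s)=(s,\eps\theta),\qquad |s|<3\eps,
\]
is timelike and lies in $W$. After dilating the coordinates by $\eps^{-1}$, the
metric $\eps^{-2}g$ converges in $C^\infty$ to the Minkowski metric, for which
$t^\pm=t\pm|x-\eps\theta|$. Hence the radar times of $\ell$ are defined near
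$p_0$, and
\begin{equation}\label{radar2}
t^\pm(p_0)=\pm\eps+O(\eps^2),\qquad dt^\pm(p_0)=dt\mp\theta\cdot dx+O(\eps).
\end{equation}
For $-2\eps\le a<b\le2\eps$ we set
\[
D(a,b)=I^+(\ell(a))\cap I^-(\ell(b)).
\]
This set depends also on $\eps$ and $\theta$. The diamond $D(-2\eps,2\eps)$
contains the coordinate ball of radius $\eps/2$ centered at $p_0$.

\begin{lemma}\label{lem_diamond}
Suppose that (H3) holds in $\cO$ and that $\eps$ is small. A solution in
$H^1_\loc(\cO)$ that vanishes near $\ell([a,b])$ vanishes in $D(a,b)$.
\end{lemma}

\begin{proof}
Let $p\in D(a,b)$. We first deform $\ell|_{[a,b]}$ to the geodesic from
$\ell(a)$ to $\ell(b)$, by replacing $\ell|_{[a,s]}$ with its geodesic chord for
$a\le s\le b$. We continue with the broken geodesics from $\ell(a)$ to $m$ to
$\ell(b)$, where $m$ moves from $\ell(b)$ to $p$ along a geodesic. This family
satisfies the hypotheses of Lemma~\ref{lem_tube}, and its last curve passes
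through $p$.
\end{proof}

\section{Examples of operators satisfying (H1)--(H3)}\label{sec_ex}

\begin{proof}[Proof of Corollary~\ref{cor0}]
(a) Consider a second order operator with a real principal symbol and smooth
coefficients that are locally uniformly real analytic in $t$. Suppose that it
is elliptic on the covectors that annihilate $\p_t$. By the theorem of Tataru,
Robbiano--Zuily and H\"ormander \cite{Ta,RZ,Ho}, its $H^1_\loc$ solutions have
unique continuation across every non-characteristic hypersurface. This applies
to $P$ because $\p_t$ is timelike, and gives (H3).

(b) The space of pairs is a Baire space \cite[Chapter 2, Theorem 4.4]{Hi}.
Hypothesis (H1) is open. So is (H2), since the null geodesics are parametrized
by a compact set of initial conditions on $\{t=0\}$. It remains to show that
(H3) holds on a residual set.

Fix a countable base of relatively compact open subsets of $\M$ that is closed
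under finite unions. For $O,O_0,O_1$ in this base, with $O_0\subset O$ and
$O_1\Subset O$, let $\mathcal A=\mathcal A(O,O_0,O_1)$ be the set of pairs
$(g,V)$ for which every solution in $H^1(O)$ that vanishes on $O_0$ vanishes on
$O_1$. The complement of $\mathcal A$ is the union over $k\ge1$ of the sets of
pairs that admit a solution with
\[
\|u\|_{H^1(O)}\le1,\qquad u|_{O_0}=0,\qquad\|u\|_{L^2(O_1)}\ge1/k.
\]
By weak compactness and Rellich's theorem, these sets are closed, even under
convergence of the coefficients in $C^1(\overline O)$. Thus $\mathcal A$ is a
$G_\delta$ set, and its union with the complement of its closure is a dense
$G_\delta$ set. Let $\mathcal R$ be the intersection of these countably many
sets.

Let $(g,V)\in\mathcal R$, and let $u$ and $p$ be as in (H3). The proof of
Lemma~\ref{lem_diamond} gives a family of timelike curves that starts on the
side where $u=0$ and reaches $p$. Hence we can choose $O,O_0,O_1$ in the base
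so that $u\in H^1(O)$ is a solution, $u|_{O_0}=0$, $p\in O_1$, and, by
Lemma~\ref{lem_tube}, all pairs near $(g,V)$ that satisfy (H3) in $O$ belong to
$\mathcal A$. By Holmgren's theorem this includes the nearby pairs that are
real analytic in the coordinates on $O$. Such pairs accumulate at $(g,V)$, by
polynomial approximation and a cutoff. So $(g,V)\in\overline{\mathcal A}$, and
therefore $(g,V)\in\mathcal A$ by the definition of $\mathcal R$. Thus $u=0$
near $p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_bdry}]
Embed $M_0$ in a closed connected manifold $N$ of the same dimension, and
extend $g$ and $V$ to $\R\times N$, independently of $t$ and with $dt$ and
$\p_t$ timelike. Then (H1)--(H3) hold with $\omega=N\setminus M_0$. Extend
$(\wt g,\wt V)$ by $(g,V)$. The extension is smooth, and it is globally
hyperbolic because $t$ is a proper temporal function.

Let $f\in C_c^\infty(U)$ and $u=G^+f$. Solve $\wt Pv=0$ in $\R\times M_0$ with
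$v=u$ on the boundary and $v=0$ for $t\ll0$, see
\cite[Theorem 24.1.1]{Ho3}. Then $u$ and $v$ have the same Cauchy data on the
boundary, so the function equal to $v$ in $\R\times M_0$ and to $u$ in $U$ is
$\wt G^+f$. Hence the two spacetimes have the same data on $U$, with $\phi_0$
the identity. The diffeomorphism in Theorem~\ref{t0} is the identity on
$\overline U$, and so it restricts to $\R\times M_0$.
\end{proof}

\section{The correspondence of light rays}\label{sec_rays}

In this section and the next two we assume the hypotheses of
Theorem~\ref{thm_local}. We use the description of a spacetime by its light
rays and skies, see \cite{Low,CN}.

Call a null covector \emph{positive} if it is positive on future timelike
vectors, and let $\cB$ be the space of maximal bicharacteristics of positive
null covectors. Restriction of covectors to a Cauchy surface $\Sigma$
identifies $\cB$ with $T^*\Sigma\setminus0$. The canonical one-form of $T^*\M$,
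restricted to the null cone, descends to a one-form $\alpha$ on $\cB$. Under
the above identification, and under its local version for any spacelike
hypersurface, $\alpha$ is the canonical one-form. The \emph{sky}
$\Lambda_p\subset\cB$ of a point $p$ consists of the bicharacteristics that
pass over $p$. It is a cone over $S^{n-1}$, and $\alpha$ vanishes on it.

Let $\phi_1$ and $\phi_2$ be compatible gauge maps. Comparing the wave front
sets of the kernels of $E$ and $\wt E$, we obtain:
\begin{equation}\label{samebichar}
\parbox{0.82\textwidth}{null covectors $\xi_1$ over $W_1$ and $\xi_2$ over
$W_2$ lie on a common bicharacteristic if and only if $\phi_{1*}\xi_1$ and
$\phi_{2*}\xi_2$ do.}
\end{equation}
Let $\cB_U\subset\cB$ be the open set of bicharacteristics that pass over $U$.
Writing $[\xi]$ for the bicharacteristic through $\xi$, we define
\[
\Psi:\cB_U\to\wt\cB,\qquad\Psi[\xi]=[\phi_{0*}\xi]\quad\text{for $\xi$ over }U.
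\]
By \eqref{samebichar}, $\Psi$ is well defined and injective. It is a
homogeneous local diffeomorphism, and $\Psi^*\wt\alpha=\alpha$. By compactness,
$\Lambda_p\subset\cB_U$ for $p$ near $p_0$. Applying \eqref{samebichar} to
$\phi$ and $\phi_0$ gives
\begin{equation}\label{psiW}
\Psi[\xi]=[\phi_*\xi]\quad\text{for $\xi$ over a point of $W$ near }p_0.
\end{equation}

\begin{lemma}\label{lem_limit}
The limit $q_0=\lim_{W\ni p\to p_0}\phi(p)$ exists, and $\Psi$ maps
$\Lambda_{p_0}$ diffeomorphically onto $\wt\Lambda_{q_0}$. In particular, every
inextendible null geodesic through $q_0$ meets $\wt U=\phi_0(U)$.
\end{lemma}

\begin{proof}
Fix $\ell$ as in Section~\ref{sec_radar}. For $p\in W$ near $p_0$, the straight
segments from $\ell(-2\eps)$ to $p$ and from $p$ to $\ell(2\eps)$ are timelike
and lie in $W$. Hence $\phi(p)$ stays in a compact diamond of $\tM$. Half-balls
are connected, so the set $C$ of limit points of $\phi(p)$ as $p\to p_0$ is
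non-empty and connected.

The incidence relation is closed in $\wt\cB\times\tM$, as one sees by
parametrizing the null geodesics by a Cauchy temporal function. So
\eqref{psiW} implies that every element of $\Psi(\Lambda_{p_0})$ passes over
every point of $C$. As $\Psi$ is injective and homogeneous, $C$ lies on two
distinct null geodesics. Their intersection is discrete, and thus
$C=\{q_0\}$. Finally, $\Psi:\Lambda_{p_0}\to\wt\Lambda_{q_0}$ induces an
injective immersion $S^{n-1}\to S^{n-1}$, which is a diffeomorphism.
\end{proof}

\section{Transfer of solutions}\label{sec_transfer}

\subsection{Observability for waves with small support}

Fix a Cauchy surface $\wt\Sigma$ through $q_0$. For a distributional solution
$v$ of $\wt Pv=0$ whose Cauchy data on $\wt\Sigma$ are supported near $q_0$, we
write $\|v\|_k$ for their norm in $H^k\times H^{k-1}$.

\begin{lemma}\label{lem_obs}
There are a closed coordinate ball $\wt B\subset\wt\Sigma$ centered at $q_0$, a
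function $\chi\in C_c^\infty(\wt U)$ and $C>0$ with the following property. If
$\wt Pv=0$ on $\tM$, the Cauchy data of $v$ are supported in $\wt B$, and
$\chi v\in H^k$ for $k=0$ or $k=1$, then
\begin{equation}\label{obs}
\|v\|_k\le C\|\chi v\|_{H^k}.
\end{equation}
Moreover, if $\chi v$ is smooth, then so is $v$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem_limit} and compactness, there are $\wt B$ and $\chi$ such
that every null geodesic through $\wt B$ meets $\{\chi\ne0\}$. All other null
geodesics meet the open set where $v=0$. Propagation of singularities gives the
last claim. It also shows that $\chi v\in H^k$ implies $v\in H^k_\loc$, and
hence $\|v\|_k<\infty$. By the closed graph theorem,
\[
\|v\|_k\le C\|\chi v\|_{H^k}+C\|v\|_{k-1}.
\]
For $s\in\{-1,0,1\}$ and $w$ supported in a ball of radius $r$ in $\R^n$, we
have $\|w\|_{H^{s-1}}\le o(1)\|w\|_{H^s}$ as $r\to0$. Otherwise Rellich's
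theorem would give a non-zero element of $H^{-1}(\R^n)$ supported at a point,
which is impossible for $n\ge2$. Thus the last term is absorbed after shrinking
$\wt B$.
\end{proof}

\subsection{The transfer operator}

Let $u$ be a finite energy solution on $\M$. We say that $v$ is a
\emph{transfer} of $u$ if $\wt Pv=0$ on $\tM$, the Cauchy data of $v$ on
$\wt\Sigma$ are supported in $\wt B$, and $\phi_0^\sharp v=u$ on $U$. By
Lemma~\ref{lem_obs} there is at most one transfer, and we denote it by $\T u$.
The same lemma shows that $\T u$ has finite energy, that it is smooth if $u$ is
smooth, and that $\T$ is linear and bounded in the energy norms on its domain.

\begin{proposition}\label{prop_transfer}
Let $\eps$ be small, let $D=D(a,b)$, and let $u=Ef$ with $f\in L^2_c(D)$. Then
$\T u$ exists, and
\begin{enumerate}
\item[(a)] $\phi^\sharp\T u=u$ on $W$;
\item[(b)] $\supp\T u\subset J^+(\phi(\ell(a)))\cup J^-(\phi(\ell(b)))$;
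\item[(c)] $\langle F,\T u\rangle=0$ whenever $F\in L^2_c(\tM)$ and $\wt EF$
vanishes near $\phi(\ell([a,b]))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $O_0\Subset W$ be a thin neighborhood of $\ell([a,b])$. We claim that there
are $h_j\in C_c^\infty(O_0)$ with $Eh_j\to u$ in $L^2_\loc(\M)$. Suppose that
$F\in L^2_c(\M)$ annihilates $Eh$ for all $h\in C_c^\infty(O_0)$. Then the
solution $EF\in H^1_\loc$ vanishes on $O_0$, and hence on $D$ by
Lemma~\ref{lem_diamond}. So $\langle F,u\rangle=-\langle EF,f\rangle=0$, and
the claim follows from the Hahn--Banach theorem.

Set $v_j=\wt E\phi_\sharp h_j$. Then
\begin{equation}\label{suppj}
\supp v_j\subset J^+(\phi(\overline{O_0}))\cup J^-(\phi(\overline{O_0})).
\end{equation}
By Lemma~\ref{lem_limit}, $\phi(\overline{O_0})$ is close to $q_0$ when $\eps$
is small, so the Cauchy data of $v_j$ are supported in $\wt B$. By
compatibility, $\phi_0^\sharp v_j=Eh_j$ on $U$ and $\phi^\sharp v_j=Eh_j$ on
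$W$. Now \eqref{obs} with $k=0$, applied to $v_i-v_j$, shows that $v_j$
converges in $L^2_\loc(\tM)$. The limit is a transfer of $u$ and satisfies (a).

By uniqueness, the limit does not depend on $O_0$. We shrink $O_0$ in
\eqref{suppj} and use that $\le$ is closed and that $\phi\circ\ell$ is future
timelike. This gives (b). For (c), choose $O_0$ so that $\wt EF=0$ on
$\phi(O_0)$. Then
$\langle F,v_j\rangle=-\langle\wt EF,\phi_\sharp h_j\rangle=0$.
\end{proof}

\begin{corollary}\label{cor_rays}
Let $p$ be near $p_0$ and let $\beta\in\Lambda_p$. The null geodesic under
$\Psi(\beta)$ is contained in
\[
J^+\big(\phi(\ell(t^-(p)))\big)\cup J^-\big(\phi(\ell(t^+(p)))\big).
\]
\end{corollary}

\begin{proof}
Let $a<t^-(p)$ and $b>t^+(p)$, so that $p\in D(a,b)$. Take Cauchy data
$(0,u_1)$ on $\Sigma_{t(p)}$, where $u_1\in L^2$ is compactly supported in
$D(a,b)$ and is singular at $p$ in all directions. Both half-waves of the
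solution $u$ depend elliptically on $u_1$, so $u$ is singular along $\beta$.
Since $\phi_0^\sharp\T u=u$ on $U$, the solution $\T u$ is singular along
$\Psi(\beta)$. Hence the null geodesic lies in $\supp\T u$. Apply
Proposition~\ref{prop_transfer}(b) and let $a\to t^-(p)$ and $b\to t^+(p)$.
\end{proof}

\section{Proof of Theorem~\ref{thm_local}}\label{sec_local}

\subsection{Recovery of the conformal structure}

We start with the rigidity lemma. The graph of $Y$ below is the cone over a
Legendrian sphere in the cosphere bundle of $\R^n$, and $h$ is its generating
function.

\begin{lemma}\label{lem_leg}
Let $n\ge2$, and let $Y=(Y',Y_n):\R^n\setminus0\to\R^n$ be smooth and
positively homogeneous of degree zero. Suppose that
\[
\eta\cdot dY(\eta)=0,\qquad Y_n\le0,\qquad Y_n(e_n)=Y_n(-e_n)=0.
\]
Then $Y$ is constant.
\end{lemma}

\begin{proof}
The function $h(\eta)=\eta\cdot Y(\eta)$ is positively homogeneous of degree
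one, and it satisfies $\nabla h=Y$ and $h(\pm e_n)=0$. Fix
$\eta'\in\R^{n-1}\setminus0$. Then $s\mapsto h(\eta',s)$ is non-increasing, and
\[
h(\eta',s)=|s|\,h(\eta'/|s|,\pm1)\to\eta'\cdot Y'(\pm e_n)
\quad\text{as }s\to\pm\infty.
\]
So $\eta'\cdot Y'(e_n)\le\eta'\cdot Y'(-e_n)$. Replacing $\eta'$ by $-\eta'$
shows that equality holds. Therefore $h(\eta',s)=\eta'\cdot Y'(e_n)$ for all
$s$, and $h$ is linear.
\end{proof}

\begin{proposition}\label{prop_conf}
The map $\phi$ extends to a time orientation preserving conformal
diffeomorphism from a neighborhood of $p_0$ onto a neighborhood of $q_0$. The
identity $\Psi[\xi]=[\phi_*\xi]$ holds over this neighborhood.
\end{proposition}

\begin{proof}
Fix $\theta=e_n$ and a small $\eps$. The null geodesic segments from $p_0$ to
$\ell(t^\pm(p_0))$ lie in $W$, apart from $p_0$ itself. By
Lemma~\ref{lem_limit}, their images under $\phi$ and the timelike curve
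$\wt\ell=\phi\circ\ell$ lie in a small neighborhood $\wt\cO$ of $q_0$. The
images are null geodesic segments that end at $q_0$. Hence the radar times
$\wt t^\pm$ of $\wt\ell$ are smooth near $q_0$, and
$\wt t^\pm(q_0)=t^\pm(p_0)$. Complete $\wt t^+,\wt t^-$ to a coordinate system
near $q_0$ by functions $y_1,\dots,y_{n-1}$.

For $p$ near $p_0$, set
\[
y_n=\wt t^+-t^+(p),\qquad S_p=\{\wt t^++\wt t^-=t^+(p)+t^-(p)\}.
\]
The covector $d\wt t^++d\wt t^-$ is timelike, so $S_p$ is a spacelike
hypersurface near $q_0$. It has the coordinates $y=(y_1,\dots,y_n)$. Each
bicharacteristic in $\Psi(\Lambda_p)$ crosses $S_p$ near $q_0$ and determines a
point $(y,\eta)\in T^*S_p\setminus0$.

For $p=p_0$, the resulting map $\Lambda_p\ni\beta\mapsto\eta\in\R^n\setminus0$
is a homogeneous diffeomorphism, by Lemma~\ref{lem_limit}. By compactness of
the sphere, this remains true for $p$ near $p_0$. Thus $\Psi(\Lambda_p)$ is a
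graph $y=Y(\eta)$, with $Y$ homogeneous of degree zero and smooth in
$(p,\eta)$. Let us verify the hypotheses of Lemma~\ref{lem_leg}.

First, $\eta\cdot dY=0$, because $\Psi^*\wt\alpha=\alpha$ and $\alpha$ vanishes
on $\Lambda_p$. Second, by \eqref{radar}, both $J^+(\wt\ell(t^-(p)))$ and
$J^-(\wt\ell(t^+(p)))$ intersect $S_p$ in $\{y_n\le0\}$. So
Corollary~\ref{cor_rays} gives $Y_n\le0$. Third, the bicharacteristic
$\beta_\pm=[dt^\pm(p)]$ passes over $\ell(t^\pm(p))\in W$. By \eqref{psiW},
$\Psi(\beta_\pm)$ passes over $\wt\ell(t^\pm(p))$. At the point where it
crosses $S_p$ we therefore have $\wt t^\pm=t^\pm(p)$, that is, $y_n=0$. Its
covector at that point is a positive multiple of $d\wt t^\pm$, and
$d\wt t^\pm$ restricts to $\pm dy_n$ on $S_p$. Hence $Y_n(\pm e_n)=0$.

By Lemma~\ref{lem_leg} there is a point $q(p)\in S_p$, depending smoothly on
$p$, such that
\[
\Psi(\Lambda_p)=\wt\Lambda_{q(p)}.
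\]
Distinct points of $\wt\cO$ have distinct skies, so \eqref{psiW} gives
$q(p)=\phi(p)$ for $p\in W$ near $p_0$.

It remains to see that a map which preserves skies is conformal, cf.\
\cite{BIL}. For a positive null covector $\xi$ at $p$, let $\wt\xi$ be the
covector of $\Psi[\xi]$ at $q(p)$. The smooth map
$(p,\xi)\mapsto(q(p),\wt\xi)$ preserves the canonical one-forms, which means
that $\xi=\wt\xi\circ dq(p)$. Since null covectors span $T^*_p\M$, the
differential $dq(p)$ is invertible. Its transpose maps the positive null cone
onto the positive null cone. So $q$ is the required extension.
\end{proof}

\subsection{Unique continuation for the second operator}

We keep writing $\phi$ for the extension. We restrict it to an open diamond
$\cO_1\ni p_0$, so small that $\cO_1$ and $\phi(\cO_1)$ are small
neighborhoods. Then $\phi$ preserves the causal relations in both directions.
The first equation in \eqref{gauge} extends $\kappa$ smoothly to $\cO_1$, and
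there is $Q\in C^\infty(\cO_1)$ such that
\[
(P+Q)\phi^\sharp v=\kappa^{\frac{n+3}{n-1}}\phi^*\wt Pv\quad\text{for all }v.
\]
Theorem~\ref{thm_local} follows once we show that $Q=0$ near $p_0$.

Write $Ru=\phi^\sharp\T u$ on $\cO_1$. For small $\eps$ and $u$ as in
Proposition~\ref{prop_transfer}, we have
\begin{equation}\label{Rprop}
(P+Q)Ru=0,\quad Ru=u\text{ on }W\cap\cO_1,\quad
\supp Ru\subset J^+(\ell(a))\cup J^-(\ell(b)).
\end{equation}
Denote the Cauchy data $(u,\p_tu)|_{\Sigma_0}$ by $\mathbf u$ and those of $Ru$
by $\mathbf R\mathbf u$, and give them the norm of $H^1\times L^2$. Taking
$\eps=4r$ and $D(-2\eps,2\eps)$, we see that $\mathbf R$ is defined and bounded
on the data supported in $\{|x|\le r\}$ when $r$ is small, and that
$\mathbf R\mathbf u$ is then supported in $\{|x|\le Cr\}$.

\begin{lemma}\label{lem_small}
For each $\delta>0$ there is $r>0$ such that
$\|\mathbf R\mathbf u-\mathbf u\|\le\delta\|\mathbf u\|$ whenever $\mathbf u$ is
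supported in $\{|x|\le r\}$.
\end{lemma}

\begin{proof}
We work with data supported in a fixed small ball, and show that $\mathbf R$ is
pseudodifferential near $x=0$ modulo a compact operator. Let
$\xi_0\in\R^n\setminus0$, and let $\tau_\pm(x,\xi)\,dt+\xi\cdot dx$ be the two
null covectors over $(x,\xi)\in T^*\Sigma_0\setminus0$. On each of the two
bicharacteristics issued from $(0,\xi_0)$ choose a point $\zeta_\pm$ over $U$.
Let $S_\pm\subset U$ be a spacelike hypersurface through its base point. Let
$A_\pm$ be a classical pseudodifferential operator of order zero, with kernel
compactly supported in $U\times U$, that is elliptic at $\zeta_\pm$ and
microsupported in a small conic neighborhood of it. Set
\[
F_\pm\mathbf u=(A_\pm u)|_{S_\pm},\qquad
\wt F_\pm\mathbf v=(A_\pm\phi_0^\sharp v)|_{S_\pm}.
\]
Here $v$ is the solution of $\wt Pv=0$ whose Cauchy data are the image of
$\mathbf v$ under $(\phi^\sharp)^{-1}$, on a Cauchy surface containing the
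image of a small disc in $\Sigma_0$. By the definition of $\T$,
\[
\wt F_\pm\mathbf R=F_\pm .
\]

Each bicharacteristic crosses a Cauchy surface exactly once. Therefore $F_\pm$
and $\wt F_\pm$ are Fourier integral operators associated with canonical
transformations defined near $(0,\xi_0)$. The transformation is the same for
$F_\pm$ and $\wt F_\pm$, by the last claim in Proposition~\ref{prop_conf}.
Compose both from the left with an elliptic Fourier integral operator
associated with its inverse. For a suitable order of this operator, we obtain
rows of classical pseudodifferential operators of orders $(1,0)$. Near
$(0,\xi_0)$, their principal symbols are non-zero multiples of
$(-i\tau_\mp,1)$, the row that extracts the half-wave with frequency
$\tau_\pm$. Collecting the two signs, we get
$\wt{\mathbf F}\mathbf R=\mathbf F$ for $2\times2$ matrices
$\mathbf F,\wt{\mathbf F}$ of pseudodifferential operators. Since
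$\tau_+\ne\tau_-$, the matrix $\wt{\mathbf F}$ is elliptic at $(0,\xi_0)$ as an
operator from $H^1\times L^2$ to $L^2\times L^2$.

Apply microlocal left parametrices of these matrices, and sum over a microlocal
partition of unity in $\xi_0$. This gives
\[
\psi(\mathbf R-I)=\mathbf A+\mathbf K,
\]
where $\psi\in C_c^\infty$ equals one near $x=0$, $\mathbf K$ is compact, and
$\mathbf A$ is a classical pseudodifferential matrix of order zero relative to
$H^1\times L^2$. By \eqref{Rprop}, $(\mathbf R-I)\mathbf u$ vanishes in
$\{x_n>0\}$. So the principal symbol of $\mathbf A$ vanishes over $\{x_n>0\}$
near the origin, and by continuity over $x=0$. Modulo a compact operator,
$\mathbf A$ is therefore of the form $\sum_j\mathbf A_jx_j$ with $\mathbf A_j$
bounded.

Let $\mathbf u_k$ have norm one and supports shrinking to the origin. Then
$\mathbf u_k\to0$ weakly, $x_j\mathbf u_k\to0$ in norm, and $\psi=1$ on the
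support of $(\mathbf R-I)\mathbf u_k$ for large $k$. Hence
$(\mathbf R-I)\mathbf u_k\to0$.
\end{proof}

\begin{lemma}\label{lem_uc2}
Let $\eps$ be small and let $|a+\eps|,|b-\eps|\le\eps/2$. If a finite energy
solution $w$ on $\tM$ vanishes near $\phi(\ell([a,b]))$, then
$\phi^\sharp w=0$ in $D=D(a,b)$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the signed squared geodesic distance near $p_0$, and set
\[
S=\{p:|t|,|x|\le20\eps,\ \sigma(\ell(a),p)=\sigma(\ell(b),p)\},
\qquad B=S\cap D.
\]
In the Minkowski case, $S$ is a disc in $\{t=(a+b)/2\}$ and $B$ is a ball of
radius $(b-a)/2$. By rescaling, for small $\eps$ the set $S$ is a spacelike
graph with slope $O(\eps)$, and $B=S\cap\{\sigma(\ell(a),\cdot)<0\}$ is a
smoothly bounded domain in it. Moreover,
\begin{equation}\label{base}
S\cap J^+(\ell(a))=S\cap J^-(\ell(b))=\overline B,
\end{equation}
and $D$ lies in the domain of dependence of $B$. The space
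$\mathcal H=H^1_0(B)\times L^2(B)$ consists of the finite energy data on $S$
that are supported in $\overline B$.

Let $u$ be the solution with given data in $C_c^\infty(B)^2$ on a Cauchy
surface containing $S$. It is of the form $Ef$ with $f\in L^2_c(D)$. By
\eqref{Rprop} and \eqref{base}, the data of $Ru$ on $S$ belong to $\mathcal H$.
The data of $u$ on $\Sigma_0$ are supported in $\{|x|\le C\eps\}$, and
$(P+Q)(Ru-u)=-Qu$. We use Lemma~\ref{lem_small} and the energy estimates
between $\Sigma_0$ and $S$, whose constants do not depend on $\eps$. For any
$\delta>0$ and all small enough $\eps$, they give
\[
\|Ru-u\|_{\mathcal H}\le C(\delta+\eps)\|u\|_{\mathcal H}.
\]
When $C(\delta+\eps)<1$, the operator $R$ extends to an invertible operator on
$\mathcal H$. Hence the data of the functions $Ru$ are dense in $\mathcal H$.

Write $w=\wt EF$ with $F\in L^2_c(\tM)$. Then $\langle F,\T u\rangle=0$ by
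Proposition~\ref{prop_transfer}(c). We apply \eqref{wronskian} on a Cauchy
surface containing $\phi(S)$, on which the data of $\T u$ are supported in
$\phi(\overline B)$. The integral in \eqref{wronskian} is invariant under
$\phi^\sharp$, and we obtain
\[
\int_B\big(Ru\,\p_\nu\phi^\sharp w-\phi^\sharp w\,\p_\nu Ru\big)=0.
\]
By density, the Cauchy data of $\phi^\sharp w$ vanish on $B$. Thus
$\phi^\sharp w=0$ in $D$.
\end{proof}

\subsection{Recovery of the potential}

Fix $n$ linearly independent unit vectors $\theta$ with $\theta_n\ge1/2$. There
is $c_0>0$ such that each $z\in\R^n$ satisfies $|\theta\cdot z|\ge c_0|z|$ for
one of them. Choose $\eps$ small, and then $r>0$ much smaller than $\eps$.
Write $B_r=\{|x|<r\}$ and let $|\tau|<r$.

We claim that $R$ is local on $\{\tau\}\times B_r$. Let $p=(\tau,x)$ and
$p'=(\tau,x')$ with distinct $x,x'\in B_r$, and choose $\theta$ with
$|\theta\cdot(x-x')|\ge c_0|x-x'|$. By \eqref{radar2}, the numbers
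$t^+(p)-t^+(p')$ and $t^-(p)-t^-(p')$ are non-zero and have opposite signs.
Choose $b$ strictly between the two values of $t^+$, and $a$ strictly between
the two values of $t^-$. By \eqref{radar}, one of $p,p'$ lies in $D=D(a,b)$ and
the other lies in the open set
\[
D^\perp=\M\setminus\big(J^+(\ell(a))\cup J^-(\ell(b))\big).
\]
Let the Cauchy data of $u$ on $\Sigma_\tau$ be supported close to $p$. If
$p\in D$, then $Ru=0$ near $p'$ by \eqref{Rprop}. If $p\in D^\perp$, then $u$
vanishes near $\ell([a,b])$ by finite speed of propagation. So $\T u$ vanishes
near $\phi(\ell([a,b]))$ by Proposition~\ref{prop_transfer}(a), and $Ru=0$ near
$p'$ by Lemma~\ref{lem_uc2}.

A partition of unity now shows that the map
\[
C_c^\infty(B_r)^2\to C^\infty(B_r),\qquad
(u,\p_tu)|_{\Sigma_\tau}\mapsto Ru|_{\{\tau\}\times B_r},
\]
does not increase supports. By Peetre's theorem \cite{Pe}, it is locally a
differential operator. It is bounded from $H^1\times L^2$ to $H^1$, so it does
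not involve $\p_tu$, and it has order zero in $u$. Thus $Ru=m(\tau,x)u$ on
$\{\tau\}\times B_r$, for a function $m$ that is independent of $u$.

Consider the smooth solutions $u$ whose data on $\Sigma_0$ are compactly
supported in $B_{r/2}$. For $|\tau|<r/4$ their data on $\Sigma_\tau$ are
supported in $B_r$. Hence $Ru=mu$ in a fixed neighborhood of $p_0$. Choosing
$u(p_0)\ne0$, we see that $m$ is smooth near $p_0$, and that $m=1$ on $W$ near
$p_0$. Moreover,
\[
0=(P+Q)(mu)=-2g(\nabla m,\nabla u)+(\Box_gm+Qm)u.
\]
At each point near $p_0$, the value and the gradient of such a solution $u$ can
be prescribed. Therefore $\nabla m=0$ near $p_0$, so that $m=1$ and $Q=0$
there. This completes the proof of Theorem~\ref{thm_local}. \qed

\section{Proof of Theorem~\ref{thm_main}}\label{sec_global}

We will use the classical fact that, in dimensions three and higher, two
conformal local diffeomorphisms on a connected manifold coincide if they
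coincide on a non-empty open set. It holds because conformal structures are of
finite type \cite[Chapter I]{Ko}.

\begin{proposition}\label{prop_ball}
Assume (i)--(iii) in Theorem~\ref{thm_main}, and let $\phi_0$ be an injective
gauge map on $U=\R\times\omega$ that satisfies \eqref{green}. Let $B\Subset N$
be a coordinate ball whose center is in $\omega$. Then $\phi_0$ extends to an
injective gauge map on $\R\times(\omega\cup B)$ that satisfies \eqref{green} on
this set.
\end{proposition}

\begin{proof}
Write $B=\{|x|<1\}$, choose $r_0>0$ with $\{|x|\le r_0\}\subset\omega\cap B$,
and set $W_0=\R\times\{|x|<r_0\}$.

\emph{Step 1: extension from $W_0$ to $\R\times B$.} Let $T>0$ and
$r_0<r_1<1$. Choose $\chi\in C_c^\infty(\R;[0,1])$ equal to one on $[-T,T]$,
and let
\[
W_s=\{(t,x):|x|<r_0+s\chi(t)\},\qquad0\le s\le r_1-r_0.
\]
By (i), we can take $|\chi'|$ so small that the graphs of
\[
t\mapsto\lambda(r_0+s\chi(t))\vartheta,\qquad0\le\lambda\le1,\ |\vartheta|=1,
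\]
are timelike. Then $\p W_s$ is timelike. Moreover, Lemma~\ref{lem_tube},
applied to these graphs with $\lambda<1$, shows that a smooth solution on $W_s$
vanishes if it vanishes on $W_0$.

Any gauge map $\phi$ on $W_s$ that equals $\phi_0$ on $W_0$ is compatible with
$\phi_0$ and with itself. Indeed, for $f\in C_c^\infty(U)$, the solution
$Ef-\phi^\sharp\wt E\phi_{0\sharp}f$ vanishes on $W_0$ and hence on $W_s$. By
the symmetry of compatibility, $Ef-\phi^\sharp\wt E\phi_\sharp f$ then vanishes
on $W_0$ for $f\in C_c^\infty(W_s)$, and hence also on $W_s$.

Consider the interval of those $s$ for which such a $\phi$ exists. It contains
$0$, and it is closed since conformal extensions are unique. If $s$ belongs to
it, Theorem~\ref{thm_local} extends $\phi$ near each point of the compact set
$\p W_s\cap\{t\in\supp\chi\}$. We may take finitely many neighborhoods of the
form
\[
\{(t,x):(t,x/|x|)\in A,\ \big||x|-r_0-s\chi(t)\big|<\eta\},
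\]
with $A$ open and a common $\eta>0$. Each component of the intersection of two
of them meets $W_s$, so the local extensions agree. Hence the interval is also
open, and it equals $[0,r_1-r_0]$. Restrict $\phi$ to
$(-T,T)\times\{|x|<r_1\}$ and let $T\to\infty$ and $r_1\to1$. We obtain a gauge
map $\phi_B$ on $\R\times B$ that equals $\phi_0$ on $W_0$.

\emph{Step 2: consistency and injectivity.} Let $\psi$ be a gauge map on an
open set $W'$, and let $K(p,z)$ be the kernel on $(\R\times B)\times W'$ of
\[
G^\pm-\phi_B^\sharp\wt G^\pm\psi_\sharp,
\]
for either sign. Suppose that $K=0$ on $W_0\times W'$. We claim that
\begin{equation}\label{claim}
K=0,\qquad\text{and}\qquad\phi_B(p)=\psi(z)\iff p=z.
\end{equation}

The kernel solves $PK=0$ in the variable $p$ outside the closed set
\[
\Gamma=\{(p,z):p=z\text{ or }\phi_B(p)=\psi(z)\}.
\]
For each $z$, the set $\Gamma_z=\{p:(p,z)\in\Gamma\}$ is discrete, and hence
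countable. Let $p=(t_1,x_1)\notin\Gamma_z$ with $|x_1|\ge r_0$. As $n\ge2$,
there is $x_0$ with $|x_0|<r_0$ such that the segment $[x_0,x_1)$ avoids the
projection of $\Gamma_z$ to $B$. The graphs of the curves \eqref{curves} then
sweep out a compact set that is disjoint from $\Gamma_z$. Pairing $K$ with a
test function supported near $z$ gives a smooth solution in a fixed
neighborhood of this compact set. By Lemma~\ref{lem_tube}, $K=0$ near $(p,z)$.
Thus $\supp K\subset\Gamma$.

The kernel $K$ is a smooth function of $z$ with values in distributions in $p$,
and $K(\cdot,z)$ is supported in $\Gamma_z$. Moreover,
\[
PK(\cdot,z)=\delta_z|_{\R\times B}-\sum_{p:\,\phi_B(p)=\psi(z)}c_p\delta_p,
\qquad c_p>0.
\]
The operator $P$ raises the order of a non-zero distribution supported at a
point by two, whereas the right-hand side has order zero. So $K(\cdot,z)=0$,
and the right-hand side vanishes. This proves \eqref{claim}.

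We apply \eqref{claim} first with $\psi=\phi_0$, for both signs. The hypothesis
holds by \eqref{green}. Transposing the conclusion gives the hypothesis for
$\psi=\phi_B$, and we apply \eqref{claim} again. It follows that $\phi_0$ and
$\phi_B$ agree on their common domain, that together they define an injective
gauge map, and that this map satisfies \eqref{green}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Since $N$ is connected and second countable, it is covered by a sequence of
coordinate balls $B_j\Subset N$ such that the center of $B_j$ lies in
$\omega\cup B_1\cup\dots\cup B_{j-1}$. Hypothesis (ii) persists when $\omega$
is enlarged. We apply Proposition~\ref{prop_ball} to these balls in turn. The
union of the resulting maps is an injective gauge map on $\R\times N$.
\end{proof}

\end{document}
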